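\documentclass[11pt, reqno]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{conjecture}{Conjecture}
\newtheorem{question}{Question}

\numberwithin{equation}{section}

\DeclareMathOperator{\Conv}{Conv}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}

\title{Reay's Relaxed Tverberg Conjecture is False}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} By Tverberg's theorem, $T(r,d)=(r-1)(d+1)+1$ points in $\R^d$ can always be split into $r$ parts whose convex hulls share a point. Reay conjectured in 1979 that this number cannot be lowered if one asks only that every $k$ of the convex hulls intersect, for any $k\geq 2$. We disprove this conjecture. For every $d\geq 20000$ there is a $c>0$ such that, for all sufficiently large $r$, any $\lfloor T(r,d)-r^c\rfloor$ points in $\R^d$ can be split into $r$ parts with pairwise intersecting convex hulls. In the opposite direction, we show that the conjecture holds for all $r$ when $k\geq\sqrt{8(d+1)}$. This was previously known for $k\geq (d+2)/2$.\end{abstract}
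\maketitle

\section{Introduction and Statement of Main Results}

Tverberg \cite{Tv} proved in 1966 that every set of $T(r,d):=(r-1)(d+1)+1$ points in $\R^d$ has a partition into $r$ parts whose convex hulls share a point. A generic set with fewer points has no such partition, and one may ask which weaker demands on the convex hulls can be met below this threshold. Leiner and Simon \cite{LS} showed that points can be saved if the hulls need only pass through the vertices of a regular polygon or of a product of such polygons (see also \cite{ST}). They introduced their problem as an alternative to a much older one, due to Reay \cite{Re}. For $2\leq k\leq r$, let $R(r,d,k)$ be the least $N$ such that any $N$ points in $\R^d$ can be partitioned into $r$ parts, every $k$ of whose convex hulls have a common point. Clearly $R(r,d,k)\leq T(r,d)$.

\begin{conjecture}[Reay, 1979]\label{conj} $R(r,d,k)=T(r,d)$ for all $d\geq 1$ and $2\leq k\leq r$.\end{conjecture}

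Helly's theorem gives the conjecture when $k>d$, and Reay proved it in the plane. Perles and Sigron \cite{PS} established it when $k\geq (d+2)/2$, when $d+1<rk/(r-k)$, and in the two cases $(r,d,k)=(4,3,2)$ and $(3,5,2)$. Asada et al.\ \cite{As} proved the general bound $R(r,d,k)\geq r(\frac{k-1}{k}d+1)$ and a colored analogue of the conjecture. Perles and Sigron expected the conjecture to fail in high dimensions, but to our knowledge no upper bound better than Tverberg's has been proved for any $(r,d,k)$. We refer to the surveys \cite{BK, BS} for further discussion. Note that a disproof requires a new partition theorem valid for \emph{every} point set of the given size. Our main result is such a theorem.

\begin{theorem}\label{thm1.1} For every $d\geq 20000$ there is a $c=c(d)>0$ such that
\begin{equation}\label{eq:1.1} R(r,d,2)\leq T(r,d)-r^c\end{equation}
for all sufficiently large $r$. In particular, Conjecture \ref{conj} is false.\end{theorem}

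We have not tried to optimize the bound on $d$, and the proof gives no explicit bound on $r$. Our second result shows that the conjecture nevertheless holds in a much larger range than was known: the linear threshold for $k$ in \cite{PS} can be replaced by one of order $\sqrt d$.

\begin{theorem}\label{thm1.2} $R(r,d,k)=T(r,d)$ whenever $\sqrt{8(d+1)}\leq k\leq r$.\end{theorem}

Most parts in the partitions of Theorem \ref{thm1.1} are $d$--simplices around a common point $p$. The saving comes from parts with only $d$ points, which we call walls. Two difficulties arise. First, every wall must intersect every other part. Second, the point set may fall into classes such that almost every simplex around $p$ takes the same number of points from each class. A saving is then needed in every class. For instance, if the set consists of equal clusters near the $d+1$ vertices of a simplex, then each cluster must be avoided by some wall, and these walls cannot have a common point. We find the walls by the Knaster--Kuratowski--Mazurkiewicz (KKM) lemma when there are at most $d$ classes, and by concentration of measure when there are $d+1$.

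The paper is organized as follows. In Section 2 we construct simplices which still intersect after many of their vertices are deleted, and we pass to a limit of hypothetical counterexamples to Theorem \ref{thm1.1}. Section 3 produces the point $p$ and the classes from a fractional Tverberg theorem with bounded weights (Proposition \ref{prop3.1}), and Section 4 converts fractional partitions into actual ones. The walls are constructed in Section 5 (Proposition \ref{prop5.1}), and Theorem \ref{thm1.1} is deduced in Section 6. Section 7, which can be read independently, contains the proof of Theorem \ref{thm1.2} and the questions that remain.

\section{Entangled Simplices and a Limit Space}

Throughout Sections 2--6 we fix $d\geq 20000$ and put $D=d+1$ and $\ell=\lfloor D/12\rfloor$. Two sets or tuples of points \emph{meet} if their convex hulls intersect. A finite set is \emph{generic} if the coordinates of its points are algebraically independent over $\mathbb{Q}$. We write $\det(x_1,\ldots,x_D)$ for the determinant of the vectors $(x_i,1)$, which is an affine function of each $x_i\in\R^d$.

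We need two facts about semi--algebraic sets of bounded complexity, that is, sets defined by a bounded number of polynomial inequalities of bounded degree in a bounded number of variables. The first is the density theorem of \cite{FGLNP}; see also \cite[Theorem 1.1]{FPS}. The second is the $\eps$--net theorem \cite{HW}, which applies because these sets have bounded VC--dimension.

\begin{theorem}\label{thm2.1} Given $\eps>0$ and a bound on the complexity, there are $\delta>0$ and $N$ with the following properties.\\
(a) If a semi--algebraic set contains an $\eps$--fraction of a product $U_1\times\cdots\times U_s$ of finite point sets, then it contains a product of subsets $U_i'\subseteq U_i$ with $|U_i'|\geq\delta|U_i|$.\\
(b) For any probability measure on a finite point set, with probability at least $1/2$ a sample of $N$ independent points hits every semi--algebraic set of measure at least $\eps$.\end{theorem}

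\subsection{Entanglement}

\begin{definition} Let $s\in\{d,D\}$. Two $s$--tuples $(a_i)$ and $(a_i')$ of points are entangled if $(a_i)_{i\in I}$ meets $(a'_i)_{i\in I}$ for every $I\subseteq\{1,\ldots,s\}$ with $|I|\geq D-\ell$. Two families of $s$--tuples are entangled if each member of one is entangled with each member of the other.\end{definition}

In particular, entangled tuples meet. The next lemma is a tolerant relative of the results on crossing families in \cite{Ar, PRT}.

\begin{lemma}\label{lem2.2} There is a $\kappa=\kappa(d)\in(0,1/4]$ with the following property. Let $s\in\{d,D\}$ and $m\geq1$, and let $U_1,\ldots,U_s$ be subsets of a generic set with $\kappa^m|U_i|\geq 1$. Then $U_1\times\cdots\times U_s$ contains $2^m$ pairwise entangled products $U_1'\times\cdots\times U'_s$ with $|U_i'|\geq\kappa^m|U_i|$.\end{lemma}

\begin{proof} By iteration it suffices to treat $m=1$. Call $2s$ distinct points $x_1,y_1,\ldots,x_s,y_s$ \emph{uniform} if the sign of the determinant of any $D$ of them, listed in this order, depends only on how many are taken from each pair $\{x_i,y_i\}$. There is an $N=N(d)$ such that every $s\times N$ array of distinct points of a generic set contains a uniform system whose $i$-th pair lies in row $i$. Indeed, color each set of $D$ columns by the order type of its $sD$ entries. Ramsey's theorem gives $2s$ homogeneous columns, and we take $x_i$ and $y_i$ from the $(2i-1)$-th and $2i$-th of these.

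We claim that a uniform system splits into two entangled tuples. For $e\in\{\pm1\}^s$, let $A_e$ have $i$-th entry $x_i$ if $e_i=1$ and $y_i$ otherwise. Fix $I$ with $|I|=D-\ell$, and suppose that the restrictions of $A_e$ and $A_{-e}$ to $I$ do not meet. Then some affine function $\varphi$ satisfies $e_i\varphi(x_i)>0>e_i\varphi(y_i)$ for all $i\in I$. Let $J\subseteq I$ have $\ell+1$ elements, and for $i\in I\setminus J$ let $z_i$ be the zero of $\varphi$ on $[x_i,y_i]$. Cramer's rule gives an affine dependence among the $D+1$ points $z_i$ ($i\in I\setminus J$) and $x_j,y_j$ ($j\in J$). Since determinants are affine in each $z_i$, uniformity shows that the coefficients $\alpha_j$ of $x_j$ and $\alpha_j'$ of $y_j$ have opposite non--zero signs, and that these signs do not depend on $e$ or $\varphi$. As
\[\sum_{j\in J}\big(\alpha_j\varphi(x_j)+\alpha_j'\varphi(y_j)\big)=0,\]
we cannot have $e_j=\sgn\alpha_j$ for all $j\in J$. Thus the sign vectors which fail for $I$ shatter no $(\ell+1)$--subset of $I$. By the Sauer--Shelah lemma they have at most $\sum_{i\leq\ell}\binom Di\leq 2^{0.42D}$ restrictions to $I$. There are at most $2^{0.42D}$ sets $I$, so the proportion of $e$ which fail for some $I$ is at most $2^{0.84D+\ell-D}<1$. This proves the claim.

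Now fill row $i$ of the array with independent uniform points of $U_i$. If $\kappa$ is small, all entries are distinct with probability at least $1/2$. Hence two independent members of $U_1\times\cdots\times U_s$ are entangled with probability at least $N^{-2s}/2$. Entanglement is a semi--algebraic condition on $2s$ points, so Theorem \ref{thm2.1}(a) completes the proof.\end{proof}

\subsection{Passing to the limit} We prove Theorem \ref{thm1.1} with
\begin{equation}\label{eq:2.1} c=\frac{1}{4\log_2(1/\kappa)}\leq\frac18.\end{equation}
Suppose that it fails. Then there are $r_i\to\infty$ and sets $X_i$ of $\lfloor T(r_i,d)-r_i^c\rfloor$ points with no partition into $r_i$ pairwise meeting parts. This property survives small perturbations, so we may assume that each $X_i$ is generic.

Let $\Omega\subset(\R^*)^d$ be the ultraproduct of the $X_i$ along a non--principal ultrafilter, where $\R^*$ is the ultrapower of $\R$. We use the framework of \cite{ES}. An \emph{internal} set is an ultraproduct of sets, and has a nonstandard cardinality. With $n=|\Omega|$ and $r=(r_i)$ we have
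\begin{equation}\label{eq:2.2} 0<Dr-n\leq r^c+D.\end{equation}
Each power $\Omega^s$ carries the Loeb probability measure $\mu$, which assigns to an internal set $E$ the standard part of $|E|/n^s$. Every measurable set differs from an internal one by a null set, and Fubini's theorem holds. Convex hulls and semi--algebraic sets are now taken over $\R^*$, and statements about finite configurations transfer to $\Omega$ by \L o\'s's theorem. The words ``finite'' and ``constant'' always refer to standard numbers, and measurable functions are real--valued. To reach a contradiction, it suffices to find an internal partition of $\Omega$ into $r$ pairwise meeting parts.

A \emph{box} is a product of internal subsets of $\Omega$ of positive measure, called its \emph{sides}. By Lemma \ref{lem2.2}, a box in $\Omega^d$ or $\Omega^D$ contains any finite number of pairwise entangled boxes. We call a set \emph{open} if, up to a null set, it is the union of countably many boxes contained in it. Finite unions and intersections of open sets are open.

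\begin{lemma}\label{lem2.3} (a) Every semi--algebraic subset of $\Omega^s$ is open.\\
(b) Let $E\subseteq\Omega^s\times\Omega^{s'}$ be open and let $\eps>0$. For almost every $A\in\Omega^s$ there are a box $B\ni A$ and an open $O\subseteq\Omega^{s'}$ such that $B\times O\subseteq E$ and $\mu(E_A\setminus O)<\eps$, where $E_A$ is the section of $E$ at $A$.\end{lemma}

\begin{proof} (a) Let $E$ be semi--algebraic, and let $U\subseteq E$ be a finite union of boxes with $\mu(E\setminus U)\geq\eps$. Up to a null set, the complement of $U$ is a finite disjoint union of boxes. Those in which $E$ has density at least $\eps/2$ have total measure at least $\eps/2$. Applying Theorem \ref{thm2.1}(a) in each of them enlarges $U$ by an amount bounded below in terms of $\eps$ and $E$. Hence $\mu(E\setminus U)<\eps$ after finitely many steps.

(b) Cover almost all of $E$ by countably many boxes $B_i\times B_i'\subseteq E$. For almost every $A$, the $B'_i$ with $A\in B_i$ cover almost all of $E_A$. Let $O$ be the union of sufficiently many of these, finite in number, and let $B$ be the intersection of the corresponding $B_i$. There are only countably many finite intersections, so almost every $A$ avoids all the null ones.\end{proof}

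We also record a general position property. For $d$--tuples $G_1,\ldots,G_D$, let $\Delta(G_1,\ldots,G_D)$ be the determinant of the coefficient vectors of the affine functions $\det(G_i,\cdot)$. This is a non--zero integer polynomial which is affine in each of the $dD$ points, and it vanishes when the $D$ functions have a common zero. By genericity it does not vanish on distinct points of $\Omega$. So a given $z\in(\R^*)^d$ lies in the affine hulls of at most $d$ pairwise disjoint $d$--subsets of $\Omega$, and consequently
\begin{equation}\label{eq:2.3} \text{the affine hull of almost every member of $\Omega^d$ avoids $z$.}\end{equation}

\section{A Fractional Tverberg Theorem}

For a function $w$ on $\Omega$ and $S=(s_1,\ldots,s_D)$, put $w(S)=\sum_i w(s_i)$. The \emph{load} of a function $\sigma$ on $\Omega^D$ is the sum $\partial\sigma$ of its $D$ marginals, so that
\[\int_\Omega w\,\partial\sigma\,d\mu=\int_{\Omega^D} w(S)\sigma(S)\,d\mu.\]
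The \emph{degree} function of a family $E\subseteq\Omega^D$ is $\deg_E=\partial 1_E$. Functions on $E$ are extended by zero. A non--negative function of load $1$ is a fractional partition of $\Omega$. We shall find one in which all simplices around a point have comparable weights.

\begin{proposition}\label{prop3.1} There is a point $p\in(\R^*)^d$ such that the family
\[H=\{S\in\Omega^D\mid p \text{ lies in the interior of } \Conv(S)\}\]
carries a measurable function of load $1$ which is bounded above and below by positive constants.\end{proposition}

\begin{proof} Let $X$ be one of the finite sets $X_i$. A positive function $\nu$ on $X$ gives a probability measure $\bar\nu$ by normalization. Let $C(\nu)$ be the intersection of all $\Conv(Y)$ with $Y\subseteq X$ and $\bar\nu(Y)>d/D$. This is the set of centerpoints, and it is non--empty by Helly's theorem. For $p\in\R^d$ and $x\in X$, let $g^+(x)$ be the probability that $p\in\Conv(x,y_1,\ldots,y_d)$, where the $y_i$ are independent with law $\bar\nu$. Let $g^-(x)$ be the probability that $p$ is an interior point of this set. As functions of $(p,\nu)$, these are upper and lower semicontinuous respectively.

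Suppose that $p\in C(\nu)$. Every closed half--space containing $p$ has weight at least $1/D$. By Theorem \ref{thm2.1}(b), the convex hull of some number $N=N(d)$ of independent points contains $p$ with probability at least $1/2$. In that event $p$ lies in the convex hull of $x$ and $d$ of these points. Hence $g^+(x)\geq\alpha:=\frac12\binom Nd^{-1}$ for all $x$, which is a form of the first selection lemma \cite{Ba}.

Now assign to each $(p,\nu)\in\Conv(X)\times[1,1/\alpha]^X$ the set
\[C(\nu)\times\{\nu'\in[1,1/\alpha]^X\mid g^-\leq 1/\nu'\leq\max(\alpha,g^+)\}.\]
This correspondence has non--empty convex values and a closed graph. Kakutani's theorem gives a fixed point, at which $g^-\leq 1/\nu\leq g^+$.

Take the ultraproduct of these fixed points, and replace $\nu$ and $g^\pm$ by their standard parts. By (\ref{eq:2.3}) we have $g^-=g^+=1/\nu$ almost everywhere. This says that the function $\nu(s_1)\cdots\nu(s_D)$ on $H$ has constant load.\end{proof}

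We fix $p$ and $H$ from now on. For $S\in H$ and $x\neq p$, the ray from $x$ through $p$ leaves $\Conv(S)$ through a facet (take the first one if there are several). Let $S[x]$ be obtained from $S$ by putting $x$ in the position of the vertex opposite this facet, and denote the removed vertex by $x^S$. For almost every $(S,x)$, the tuple $S[x]$ is the unique member of $H$ obtained by substituting $x$ for an entry of $S$. Preimages of null sets under $(S,x)\mapsto S[x]$ are null.

\begin{lemma}\label{lem3.2} There are a partition of $\Omega$ into internal sets $V_1,\ldots,V_t$, and positive integers $d_1,\ldots,d_t$ with sum $D$, such that the following hold.\\
(a) Almost every $S\in H$ has exactly $d_j$ entries in $V_j$, and $\mu(V_j)=d_j/D$.\\
(b) If $w(S)=0$ for almost every $S\in H$, then the measurable function $w$ is almost everywhere constant on each $V_j$.\\
(c) If $t=D$, then almost every member of $V_1\times\cdots\times V_D$ lies in $H$.\end{lemma}

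\begin{proof} Call a measurable $V\subseteq\Omega$ \emph{invariant} if $1_V(x)=1_V(x^S)$ for almost every $(S,x)\in H\times\Omega$. The invariant sets form a Boolean algebra. We claim that $1_V(S)$ is almost everywhere constant on $H$ when $V$ is invariant. For almost every $(S,S')\in H\times H$, the $2D$ entries together with $p$ are in general position. Consider the polytope of all representations of $p$ as a convex combination of these entries. Its vertices correspond to the $D$--subsets which lie in $H$, and adjacent vertices differ by the exchange of one point. As the graph of a polytope is connected, $1_V(S)=1_V(S')$.

Integrating against the function of Proposition \ref{prop3.1} shows that the constant is $D\mu(V)$, which is therefore an integer. So, modulo null sets, the algebra is finite. We let the $V_j$ be internal representatives of its atoms, and this gives (a). In (b) we have $w(x)=w(x^S)$ almost everywhere, so each set $\{w>a\}$ is invariant. For (c), start with a random $S\in H$ and insert the entries of a random member of $V_1\times\cdots\times V_D$ one at a time. By (a), each of them replaces the entry of $S$ in the same set $V_j$.\end{proof}

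We call $V_1,\ldots,V_t$ the \emph{classes}. A tuple or an internal set is \emph{balanced} if, for some possibly nonstandard integer $q$, it has exactly $d_jq$ elements in $V_j$ for each $j$.

\section{From Fractional to Actual Partitions}

Only those members of $H$ which meet the walls will be available as parts. We show in this section that few simplices need to be given up in rounding, provided that each point lies in many of the available ones.

\begin{definition} A measurable $H_0\subseteq H$ is flexible if (i) it carries a function $\sigma_0$ of load $1$ which is bounded above and below by positive constants, and (ii) every bounded measurable $w$ with $w(S)=0$ for almost every $S\in H_0$ is almost everywhere constant on each class.\end{definition}

By Section 3, $H$ itself is flexible.

\begin{definition} An open $H'\subseteq H$ is matchable if there is an $\eps>0$ such that, for every $\xi>0$, there are a finite integer $K$ and an internal $W_0$ with $\mu(W_0)<\xi$ having the following property: if $W\supseteq W_0$ is internal, $\mu(W)<\eps$, and $\Omega\setminus W$ is balanced, then all but at most $K$ points of $\Omega\setminus W$ can be partitioned internally into members of $H'$.\end{definition}

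\begin{lemma}\label{lem4.1} Let $H_0$ be flexible and let $\beta>0$. There is an $\eps\in(0,1)$ such that every open $H'\subseteq H$ with $\mu(H_0\setminus H')<\eps$ and $\deg_{H'}\geq\beta$ almost everywhere is matchable.\end{lemma}

\begin{proof} We take $\eps$ sufficiently small. Implied constants depend only on $d$, $H_0$, and $\beta$. Given $H'$ and $\xi$, choose a finite union of boxes $H''\subseteq H'$, consisting of balanced tuples, so large that $\mu(H_0\setminus H'')<\eps$ and that $\deg_{H''}\geq\beta/2$ at every point outside an internal set $W_0$ of measure less than $\xi$. The classes and the sides of these boxes generate a finite partition of $\Omega$ into \emph{cells}. Let $W$ be as in the definition.

\emph{Step 1: Removing atypical points.} The set where $\deg_{H_0\setminus H''}>\sqrt\eps$ agrees almost everywhere with an internal set of measure at most $D\sqrt\eps$. Cover the points of this internal set which are not in $W$ greedily by disjoint members of $H''$ avoiding $W$. This is possible because each of these points has degree at least $\beta/2$, while the unavailable points always have measure $O(\sqrt\eps)$. In the same way, cover the remainder of each cell whose remainder is null. The set $\Omega'\subseteq\Omega\setminus W$ of uncovered points is balanced, has measure $1-O(\sqrt\eps)$, and intersects each cell in the empty set or in a set of positive measure. With $H_1=H_0\cap H''\cap(\Omega')^D$, we have
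\begin{equation}\label{eq:4.1} \deg_{H_0\setminus H_1}=O(\sqrt\eps)\quad\text{almost everywhere on }\Omega'.\end{equation}

\emph{Step 2: A fractional partition of $\Omega'$.} For $E\subseteq\Omega^D$, let $L_Ew$ be the load of the function $S\mapsto w(S)$ on $E$. Then $L_E$ is self--adjoint on $L^2(\Omega)$, and
\begin{equation}\label{eq:4.2} \langle L_Ew,w\rangle=\int_Ew(S)^2d\mu,\qquad L_Ew=\deg_E\cdot\, w+J_Ew,\end{equation}
where $J_E$ is an integral operator with kernel bounded by $D^2$. Thus $\|J_Ew\|_\infty\leq D^2\|w\|_2$, and $J_E$ is Hilbert--Schmidt by Bessel's inequality. Flexibility bounds $\deg_{H_0}$ away from zero, so $L_{H_0}$ is a compact perturbation of an invertible operator. Its quadratic form is therefore bounded below on the orthogonal complement of its kernel $\mathcal N$. The members of $\mathcal N$ are bounded by (\ref{eq:4.2}). Hence $\mathcal N$ consists exactly of the functions which take constant values $w_j$ on the classes with $\sum_jd_jw_j=0$.

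Let $F$ be the space of functions in $\mathcal N^\perp$ which vanish outside $\Omega'$. It is preserved by $L_{H_1}$. For $w\in F$, (\ref{eq:4.1}) gives
\[\int_{H_0\setminus H_1}w(S)^2d\mu\leq D\int_\Omega\deg_{H_0\setminus H_1}w^2\,d\mu=O(\sqrt\eps)\|w\|_2^2.\]
So $L_{H_1}$ is invertible on $F$, with inverse of norm $O(1)$. The function $h=1_{\Omega'}-\partial(\sigma_01_{H_1})$ lies in $F$ because $\Omega'$ is balanced, and $\|h\|_\infty=O(\sqrt\eps)$. Let $w\in F$ solve $L_{H_1}w=h$. Then $\|w\|_2=O(\sqrt\eps)$, and so $\|w\|_\infty=O(\sqrt\eps)$ by (\ref{eq:4.1}) and (\ref{eq:4.2}). Therefore $\sigma(S)=\sigma_0(S)+w(S)$ is positive on $H_1$ and has load $1_{\Omega'}$.

\emph{Step 3: Rounding.} A \emph{pattern} is a $D$--tuple $\pi$ of cells whose product intersects $H_1$ in positive measure. Such a product lies in $H''$. Let $v_\pi$ be the vector which counts the occurrences in $\pi$ of each cell $C$ intersecting $\Omega'$. Integrating $\sigma$ gives
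\[(\mu(C\cap\Omega'))_C=\sum_\pi a_\pi v_\pi,\qquad\text{with all } a_\pi>0.\]
A vector orthogonal to all $v_\pi$ defines a function on $\Omega'$ in the kernel of $L_{H_1}$. By Step 2, this function is the restriction of a member of $\mathcal N$. As $\Omega'$ is balanced, the vector is also orthogonal to $(|C\cap\Omega'|/n)_C$. Hence the latter lies in the span of the $v_\pi$ over $\R^*$. It can therefore be written as $\sum_\pi a_\pi'v_\pi$ with each $a'_\pi$ infinitely close to $a_\pi$, and so positive. We can now choose $\lfloor na_\pi'\rfloor$ tuples of each pattern $\pi$ in $\Omega'$, all disjoint. At most $D$ points per pattern are left over, and the number of patterns is bounded independently of $W$.\end{proof}

\section{Constructing the Walls}

A \emph{wall of class $j$} is a $d$--tuple with $d_j-1$ entries in $V_j$ and $d_i$ entries in $V_i$ for each $i\neq j$. The following proposition is the heart of the proof.

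\begin{proposition}\label{prop5.1} There are a matchable $H'\subseteq H$ and boxes $\cG_1,\ldots,\cG_t\subseteq\Omega^d$ such that every member of $\cG_j$ is a wall of class $j$ which meets every member of $H'$ and every member of $\cG_i$ for all $i\neq j$.\end{proposition}

In both cases below, the degree condition of Lemma \ref{lem4.1} is obtained in the same way. For a box $B\subseteq\Omega^D$, let $B^+$ be the open family of all $S\in H$ which differ from a member of $B$ in at most one position. By the definition of degree,
\begin{equation}\label{eq:5.1} \text{if $T[x]\in H'$ for at least half of the $T\in B$, then $\deg_{H'}(x)\geq\mu(B)/2$.}\end{equation}

\subsection{At most $d$ classes}

\begin{proof}[Proof of Proposition \ref{prop5.1} for $t\leq d$] Choose pairwise entangled boxes $B^0,\ldots,B^t\subseteq H$. Let $\eps$ be given by Lemma \ref{lem4.1} for $H_0=H$ and $\beta=\min_i\mu(B^i)/2$. We shall build a finite configuration by successive choices from sets of positive measure. By Fubini's theorem, we may require that the whole configuration avoid any null set fixed in advance, and that each choice avoid any null set determined by the earlier ones. In particular, its points together with $p$ will be in general position, every member of $H$ formed from them will be balanced, and Lemma \ref{lem2.3} will apply to all its subtuples.

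\emph{Step 1: A polytope which controls all points of $\Omega$.} Choose $y_j\in V_j$ for $1\leq j\leq t$. By Theorem \ref{thm2.1}(b) we can choose finite samples $\cT^i\subseteq B^i$ such that, for all $z$ and all $x\neq p$,
\begin{equation}\label{eq:5.2} z\in\bigcap_{T\in\cT^i}\Conv(T[x])\quad\Longrightarrow\quad\mu\{T\in B^i\mid z\notin\Conv(T[x])\}\leq\frac{\mu(B^i)}{2D^2}.\end{equation}
Let $\cT=\bigcup_i\cT^i$. For $T\in\cT$, let $b_1,\ldots,b_D$ be its barycentric coordinate functions, rescaled so that $b_u(p)=1$ for all $u$. Let $\Omega_{T,u}$ be the set of $x$ which occupy position $u$ in $T[x]$. It has positive measure, since it contains the $u$-th side of the box from which $T$ was drawn. For $x\in\Omega_{T,u}$ we have $b_u(x)>0$, and $\Conv(T[x])$ is given by the inequalities
\begin{equation}\label{eq:5.3} b_u(z)\geq0,\qquad b_v(z)\geq\frac{b_v(x)}{b_u(x)}\,b_u(z)\quad(v\neq u).\end{equation}
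For each of the finitely many triples $(T,u,v)$ with $v\neq u$, list $\Omega_{T,u}$ in decreasing order of $b_v/b_u$. Let $P^\tau$ be the polytope obtained by imposing, for every triple, the inequality $b_u\geq0$ and the $v$-th inequality (\ref{eq:5.3}) of the $\tau$-th point of the list. It has finitely many vertices, it increases with $\tau$, and
\begin{equation}\label{eq:5.4} \text{$P^\tau\subseteq\Conv(T[x])$ for all $T\in\cT$, unless $x$ is among the first $\tau$ points of some list.}\end{equation}

Let $E^\tau$ be the set of $d$--tuples which meet $P^\tau$, and let $\gamma$ be the limit of $\mu(E^{\lceil n/m\rceil})$ as the finite integer $m$ tends to infinity. The internal condition $|E^{\lceil n/m\rceil}|>(\gamma-1/m)n^d$ holds for all large finite $m$, and hence for some infinite $m_0$. Put $\tau_0=\lceil n/m_0\rceil$. Then $\tau_0/n$ is infinitesimal, and almost every $d$--tuple which meets $P^{\lceil n/m\rceil}$ for all large finite $m$ also meets $P^{\tau_0}$.

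\emph{Step 2: Walls through a common point.} By Theorem \ref{thm2.1}(b), choose a finite sample $\cR\subseteq H$ such that
\begin{equation}\label{eq:5.5} z\in\bigcap_{S\in\cR}\Conv(S)\quad\Longrightarrow\quad\mu\{S\in H\mid z\notin\Conv(S)\}<\eps/2.\end{equation}
By Step 1 there is a finite $m$ such that every facet of a member of $\cR$ which meets $P^{\lceil n/m\rceil}$ also meets $P^{\tau_0}$. For each triple $(T,u,v)$, choose a point $x$ among the first $\lceil n/m\rceil$ points of its list. Let $\cS\subseteq H$ consist of the resulting simplices $T[x]$ and the members of $\cR$. The polytope $Z=\bigcap_{S\in\cS}\Conv(S)$ has $p$ in its interior and lies in $P^{\lceil n/m\rceil}$.

As $t\leq d$, the simplex $Y=\Conv(y_1,\ldots,y_t)$ avoids $p$. For $y\in Y$, let $z(y)$ be the point at which the ray from $y$ through $p$ leaves $Z$. Let $Y_j$ be the closed set of those $y$ for which $z(y)$ lies on a facet of a member of $\cS$ that is a wall of class $j$. Suppose that $y\in\Conv\{y_i\mid i\in J\}$. The point $z(y)$ lies on some facet $G$, say of class $j$, and then $p\in\Conv(G\cup\{y_i\mid i\in J\})$. By Carath\'eodory's theorem, $D$ of these points form a member of $H$. This member is balanced, while $G$ has only $d_j-1$ points in $V_j$, so $j\in J$. Thus the face of $Y$ indexed by $J$ is covered by the $Y_j$ with $j\in J$. By the KKM lemma, all the $Y_j$ have a common point. We obtain $z\in Z$ and facets $G_1,\ldots,G_t$ of members of $\cS$ such that $G_j$ is a wall of class $j$ and $z\in\Conv(G_j)$.

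Each $G_j$ is a facet of some $S\in\cR$ or of some $T[x]$, and we call $S$ or $T$ its \emph{source}. A wall retains all but at most two entries of its source, and walls with different sources are disjoint as sets of points. If the source of $G_j$ lies in $\cR$, then $G_j$ meets $P^{\tau_0}$ by the choice of $m$. In this case it meets a set $Q_j$ of at most $D$ vertices of $P^{\tau_0}$.

\emph{Step 3: Thickening the walls.} We assign to each point $a$ of the configuration an internal set $N(a)\ni a$ of positive measure, and write $N(A)$ for the resulting box around a tuple $A$. By Lemma \ref{lem2.3}, this can be done so that:
\begin{itemize}
\item[(i)] $N(a)$ lies in the class of $a$, and $N(T)\subseteq B^i$ for $T\in\cT^i$;
\item[(ii)] if $G_i$ and $G_j$ have different sources, then all members of $N(G_i)$ meet all members of $N(G_j)$;
\item[(iii)] if the source of $G_j$ lies in $\cR$, then all members of $N(G_j)$ meet $Q_j$;
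\item[(iv)] there is an open $O\subseteq H$ with $\mu(H\setminus O)<\eps$ whose members meet all members of every $N(G_j)$.
\end{itemize}
For (iii), note that $P^{\tau_0}$ was fixed before $\cR$ was chosen. For (iv), apply Lemma \ref{lem2.3}(b) with error $\eps/(2t)$ to the relation ``$G$ meets $S$ and $S\in H$'', and use (\ref{eq:5.5}) at the point $z$.

For each source $A$, choose $t$ pairwise entangled boxes in $N(A)$. If $G_j$ has source $A$, obtain $\cG_j$ from $N(G_j)$ by shrinking the sides which come from $A$ to those of the $j$-th box. Then members of $\cG_i$ and $\cG_j$ meet for $i\neq j$. This follows from (ii) if the sources differ, and from entanglement on at least $D-4$ positions if they agree.

There are at most $t$ sources, so some sample $\cT^i$ contains none of them. Define the open family
\[H'=O\cup\{S\in(B^i)^+\mid \Conv(S)\text{ contains all the sets }Q_j\}.\]
Each member of the second family meets each member of $\cG_j$. If the source of $G_j$ lies in $\cR$, this follows from (iii). Otherwise the source lies in some $\cT^{i'}$ with $i'\neq i$, and we use the entanglement of $B^i$ and $B^{i'}$ on at least $D-3$ positions.

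Finally, the sets $Q_j$ contain at most $D^2$ points in all. Since $\tau_0/n$ is infinitesimal, (\ref{eq:5.4}) and (\ref{eq:5.2}) show that, for almost every $x$, at least half of the $T\in B^i$ have $T[x]\in H'$. So $H'$ is matchable by (\ref{eq:5.1}) and Lemma \ref{lem4.1}.\end{proof}

\subsection{Exactly $d+1$ classes} Here we use concentration of measure in the following form. If $A$ is a subset of a product of at most $D$ finite probability spaces, then
\begin{equation}\label{eq:5.6} \Pr(A)\cdot\Pr(\text{the Hamming distance to $A$ is at least }\rho)\leq e^{-\rho^2/D}.\end{equation}
This follows by applying the bounded differences inequality \cite{Mc} to both tails of the distance to $A$. We put
\[\eta=\frac1{8D^2},\qquad\rho=\Big\lceil\sqrt{D\ln(16D^3)}\Big\rceil.\]
The assumption $d\geq20000$ ensures that $2\rho+2\leq\ell$.

\begin{proof}[Proof of Proposition \ref{prop5.1} for $t=D$] Let $\lambda$ be the normalized restriction of $\mu$ to $\Pi=V_1\times\cdots\times V_D$. For $x\in V_i$, let $\lambda_x$ be the measure obtained by fixing the $i$-th entry to be $x$. Almost all of $\Pi$ lies in $H$ by Lemma \ref{lem3.2}(c).

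\emph{Step 1: Stopping points on $D$ rays.} For each $1\leq j\leq D$, choose $y_j\in V_j$ so that $S[y_j]$ is balanced for almost every $S$. The ray from $y_j$ through $p$ then leaves almost every $S\in\Pi$ through the facet which omits position $j$. By (\ref{eq:2.3}), each exit point occurs only for a null set of $S$. Taking quantiles, we obtain points $z_j(\theta)$, moving away from $p$ along the ray as $\theta\in(0,1)$ increases, such that the open set
\[\Lambda_j(\theta)=\{S\in\Pi\cap H\mid\text{the facet of $S$ omitting position $j$ meets }[p,z_j(\theta)]\}\]
has $\lambda$--measure $\theta$. Put $\Lambda_j(0)=\emptyset$. Let $\theta_j\in[0,\eta]$ be the supremum of the $\theta$ for which $\lambda_x(\Lambda_j(\theta))\leq\eta$ for almost every $x\in\Omega$. The supremum is attained by monotone convergence. Thus $H_0=(\Pi\cap H)\setminus\bigcup_j\Lambda_j(\theta_j)$ satisfies
\begin{equation}\label{eq:5.7} \lambda_x(H_0)\geq1-\frac1{8D}\quad\text{for almost every }x.\end{equation}

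\emph{Step 2: $H_0$ is flexible.} Consider the space of bounded measurable functions $w$ which have the same mean $\bar w$ on all classes, with the $L^\infty$ norm. For $E\subseteq\Pi$, the operator $\tilde L_Ew(x)=\int_Ew(S)\,d\lambda_x$ preserves this space. We have $\tilde L_\Pi w=w+d\bar w$, so $\|\tilde L_\Pi^{-1}\|\leq2$, and (\ref{eq:5.7}) gives $\|\tilde L_\Pi-\tilde L_{H_0}\|\leq1/8$. Hence $\tilde L_{H_0}$ has an inverse of norm at most $8/3$. The solution of $\tilde L_{H_0}w(x)=1-\lambda_x(H_0)$ satisfies $\|w\|_\infty\leq1/(3D)$. So the function $1+w(S)$ on $H_0$ lies between $2/3$ and $4/3$ and has constant load, which proves (i). For (ii), subtract from $w$ a function with constant values on the classes, summing to zero, so as to equalize its means. This does not change $w(S)$ on $\Pi$, and the result vanishes because $\tilde L_{H_0}$ is injective.

\emph{Step 3: Walls which differ in few positions.} There are finitely many boxes $C^i\subseteq\Pi$, whose union has $\lambda$--measure greater than $1/2$, such that each $C^i$ is entangled with some box $B^i\subseteq\Pi$. To find them, repeatedly split the uncovered part of $\Pi$ into boxes and apply Lemma \ref{lem2.2} in each. Every round covers at least a $\kappa^D$--fraction of what is left. Let $\eps$ be given by Lemma \ref{lem4.1} for $H_0$ and $\beta=\min_i\mu(B^i)/2$, and put $\theta_j'=\theta_j+\eps/(2D)$.

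As $\theta_j'>\theta_j$, we have $\lambda_x(\Lambda_j(\theta_j'))>\eta$ for a set of $x$ of positive measure. Since $\Lambda_j(\theta_j')$ is open, it contains a finite union of boxes $A_j$ with $\lambda_x(A_j)>\eta$ for some $x$. Apply (\ref{eq:5.6}) to the section of $A_j$ at $x$, and allow one more change in the position of $x$. This shows that the tuples of $\Pi$ within Hamming distance $\rho$ of $A_j$ have $\lambda$--measure at least $1-1/(2D)$. These $D$ neighborhoods are finite unions of boxes, and their intersection has measure at least $1/2$. Consequently some $C^i$ contains a box $C$ with the following property. For each $j$ there are a box $A_j'\subseteq A_j$ and a set $I_j$ of at most $\rho$ positions such that, outside $I_j$, each side of $C$ lies in the corresponding side of $A'_j$.

Choose $D$ pairwise entangled boxes in $C$. In the $j$-th of these, replace the sides in the positions $I_j$ by those of $A_j'$. This gives a box in $\Lambda_j(\theta_j')$, and we let $\cG_j$ be obtained from it by deleting the $j$-th side. The members of $\cG_j$ are walls of class $j$ which meet $[p,z_j(\theta'_j)]$. We have altered or deleted at most $\rho+1$ positions in each box, and $2\rho+2\leq\ell$. So, by entanglement, the members of $\cG_j$ meet all members of $\cG_{j'}$ for $j'\neq j$, and all members of $(B^i)^+$. They therefore meet every member of the open family
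\[H'=\{S\in H\mid z_j(\theta_j')\in\Conv(S)\text{ for all }j\}\cup(B^i)^+.\]
We have $\mu(H_0\setminus H')\leq\sum_j(\theta_j'-\theta_j)<\eps$, and $\deg_{H'}\geq\beta$ almost everywhere by (\ref{eq:5.1}). Thus $H'$ is matchable.\end{proof}

\section{Completing the Partition}

It remains to deal with the exceptional points $W_0$ and with the fact that the classes need not have exactly the right sizes. The walls solve both problems, because any point can be attached to a suitable wall. This step follows the absorbing method of R\"odl, Ruci\'nski, and Szemer\'edi \cite{RRS}.

\begin{lemma}\label{lem6.1} For every box $\cG\subseteq\Omega^d$ there is a $\xi>0$ with the following property. Let $U\subseteq W$ be internal sets with $\mu(W)<\xi$, and let $0\leq M\leq n^{2c}$. Then there is an internal family of pairwise disjoint members $G_x$ $(x\in U)$ and $F_1,\ldots,F_M$ of $\cG$, each consisting of $d$ distinct points outside $W$, such that the sets $G_x\cup\{x\}$ and $F_i$ all meet pairwise.\end{lemma}

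\begin{proof} Choose pairwise entangled boxes $\cG^0,\ldots,\cG^D\subseteq\cG$. By Lemma \ref{lem2.3}(a) we may shrink them so that $\Delta$ has constant non--zero sign on $\cG^1\times\cdots\times\cG^D$. We claim that every $x\in\Omega$ has an index $i\geq1$ such that $\det(G,x)$ has the same non--zero sign for all $G\in\cG^i$. Otherwise, changing one entry at a time, we find for each $i\geq1$ a tuple $G_i$ with $\det(G_i,x)=0$ whose entries lie on segments joining points of the respective sides of $\cG^i$. Then $\Delta(G_1,\ldots,G_D)=0$. This is impossible, as $\Delta$ is affine in each point.

For $i\geq1$, choose two entangled boxes $\cG^{i,+},\cG^{i,-}\subseteq\cG^i$. Assign each $x\in U$ to one of these $2D$ boxes according to its index and sign, and choose $G_x$ from that box greedily. This is possible if $\xi$ is small compared with the measures of all the sides. Walls from different boxes meet. Suppose that $x$ and $x'$ are assigned to the same box and that a hyperplane strictly separates $G_x\cup\{x\}$ from $G_{x'}\cup\{x'\}$. The hyperplane cuts the $D$ segments joining corresponding entries in $D$ points of determinant zero. But this determinant is a convex combination of numbers $\det(G,x)$ and $\det(G,x')$ with $G$ in the box, all of the same sign. So the two sets meet.

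Finally, delete $W$ and all points used so far from the sides of $\cG^0$, which leaves a box. If $M>0$, apply Lemma \ref{lem2.2} to it with $m=\lceil 2c\log_2n\rceil$. By (\ref{eq:2.1}) we obtain at least $M$ pairwise entangled products whose sides have size at least a constant times $n^{1/2}$. As $M\leq n^{1/4}$, we can choose the $F_i$ from distinct products greedily.\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.1}] Take $H'$ and $\cG_1,\ldots,\cG_t$ from Proposition \ref{prop5.1}. Let $\xi>0$ be smaller than the $\eps$ in the definition of matchability of $H'$, and smaller than the constants of Lemma \ref{lem6.1} for all the $\cG_j$. Matchability provides $K$ and $W_0$ with $\mu(W_0)<\xi/(2D)$. Choose an internal $U\supseteq W_0$ with $\mu(U)<\xi/D$ which intersects every class in positive measure. Put
\[M=D(r+K)-n,\]
so that $0<M\leq n^{2c}$ by (\ref{eq:2.2}). Let $M_1=M$ and $M_j=0$ for $j>1$, and define
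\[u_j=d_j(r+K)-|V_j\setminus U|-M_j.\]
These integers sum to $|U|$. They are positive, because $u_j/n$ has standard part $\mu(U\cap V_j)$. Partition $U$ arbitrarily into internal sets $U_j$ with $|U_j|=u_j$.

Apply Lemma \ref{lem6.1} to $\cG_j$, $U_j$, and $M_j$ for $j=1,\ldots,t$ in turn, each time avoiding $U$ and all points already used. We obtain $|U|+M$ disjoint parts, whose union $W\supseteq U$ has measure $D\mu(U)<\xi$. Each part contains one of the chosen walls, and exactly $u_j+M_j$ of these walls have class $j$. Hence
\[|V_j\setminus W|=|V_j\setminus U|-d_j(|U|+M)+u_j+M_j=d_j(r+K-|U|-M).\]
So $\Omega\setminus W$ is balanced, and by matchability it contains at least $r-|U|-M$ disjoint members of $H'$.

We now have at least $r$ disjoint parts, and they meet pairwise. Indeed, members of $H'$ have $p$ in common, parts built from the same $\cG_j$ meet by Lemma \ref{lem6.1}, and all other pairs meet by Proposition \ref{prop5.1}. Adding the unused points and any surplus parts to one of the parts gives an internal partition of $\Omega$ into $r$ pairwise meeting sets. This contradicts the choice of the $X_i$.\end{proof}

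\section{Reay's Conjecture for Large $k$}

We return to arbitrary $d\geq1$ and keep the notation $D=d+1$. Like Perles and Sigron \cite{PS}, we place $r-1$ points on each of $D$ rays from the origin. We space them geometrically, which allows a counting argument in the spirit of Dushnik's work on families of permutations \cite{Du}.

\begin{proof}[Proof of Theorem \ref{thm1.2}] Let $v_1,\ldots,v_D$ be the vertices of a simplex with centroid at the origin, and let $L=k+1$. Consider the $T(r,d)-1$ points $v_i/L^m$ with $1\leq i\leq D$ and $1\leq m\leq r-1$. We say that $v_i/L^m$ lies on ray $i$ and has weight $L^m$. Suppose that these points are partitioned into $r$ parts, any $k$ of whose convex hulls intersect. Every ray is missed by some part.

If a part $A$ has points on ray $i$, let $\alpha_i(A)$ and $\omega_i(A)$ be their least and greatest weights. Every $z\in\R^d$ is uniquely of the form $\sum_i\lambda_iv_i$ with $\min_i\lambda_i=0$. If $A$ misses some ray and $z\in\Conv(A)$, then writing $z$ as a convex combination shows that $\lambda$ is supported on the rays used by $A$, and that
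\begin{equation}\label{eq:7.1} \sum_i\lambda_i\alpha_i(A)\leq1\leq\sum_i\lambda_i\omega_i(A).\end{equation}

Let $a=\lceil\sqrt{D/2}\rceil$. Since $D/a+2a=\sqrt{8D}+2(a-\sqrt{D/2})^2/a<k+1$, we have
\begin{equation}\label{eq:7.2} \lceil D/a\rceil+2a-1\leq k.\end{equation}
We shall select at most this many parts whose convex hulls have no common point. Start with $I=\{1,\ldots,D\}$. As long as some part misses more than $a$ rays of $I$, select it and delete those rays from $I$. If $g$ parts are selected in this way, then $|I|\leq D-ag$. If $I$ is empty we are done, by (\ref{eq:7.1}).

Otherwise, let $\delta(A)$ be $|I|$ minus the number of points of $A$ on the rays of $I$. These numbers sum to $r|I|-(r-1)|I|=|I|$, and each is at most $a$. So we can select $q=\lceil|I|/a\rceil$ parts $A_1,\ldots,A_q$ with $\delta(A_j)\geq1$. Each of them misses a ray, and each has more than one point on at most $a-1$ rays of $I$. On a ray $i\in I$ used by all the $A_j$, say that the one with the largest $\alpha_i$ \emph{wins}. One of them, say $A_1$, wins on at most $|I|/q\leq a$ rays. For each ray of $I$ on which $A_1$ wins or has more than one point, select a part which misses that ray.

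We have selected at most $g+q+2a-1$ parts, which is at most $k$ by (\ref{eq:7.2}). So their convex hulls have a common point $z$. Every ray $i$ with $\lambda_i>0$ lies in $I$ and is used by all the selected parts. Hence $A_1$ has just one point on it and does not win there, so that $\alpha_i(A_j)\geq L\omega_i(A_1)$ for some $j$. Now (\ref{eq:7.1}) gives
\[k\geq q\geq\sum_{j=1}^q\sum_i\lambda_i\alpha_i(A_j)\geq L\sum_i\lambda_i\omega_i(A_1)\geq L=k+1,\]
a contradiction.\end{proof}

For large $d$ and $r$, Theorems \ref{thm1.1} and \ref{thm1.2} leave open the range $3\leq k<\sqrt{8(d+1)}$. Our proof of Theorem \ref{thm1.1} also says nothing about small $r$, and in particular about Perles's expectation (see \cite{BK}) that the conjecture already fails for $r=3$.

\begin{question} Is $R(r,d,3)<T(r,d)$ for some $r$ and $d$? Is $R(3,d,2)<T(3,d)$ for some $d$? What is the least dimension in which Conjecture \ref{conj} fails?\end{question}

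\end{document}
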